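\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark*}{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mt}{\widetilde{M}}

\begin{document}

\title[Quasigeodesic flows on finite covers]{Quasigeodesic Anosov and Pseudo-Anosov Flows on Finite Covers of $3$-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which closed $3$-manifolds have a finite cover carrying a pseudo-Anosov flow. They are the aspherical manifolds that are not modelled on $\EE^3$, Nil or $\HH^2\times\RR$, and the flow can always be chosen uniformly quasigeodesic. On a non-geometric manifold the flow can be chosen Anosov under a parity hypothesis on the hyperbolic pieces, with no condition on the Seifert pieces or on the gluing maps. The main tool is a local operation which replaces a cusp or a singular orbit of a pseudo-Anosov suspension by hyperbolic periodic orbits running in both directions.
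\end{abstract}

\maketitle

\section*{Introduction}

A flow on a closed manifold is \emph{uniformly quasigeodesic} if, in the universal cover, the duration of an orbit segment is bounded by a fixed linear function of the distance between its ends. This property links the dynamics of the flow to the large scale geometry of the fundamental group. Suspension flows have it \cite{Zeg93}. On a closed hyperbolic $3$-manifold, an Anosov flow has it exactly when it is not $\RR$-covered \cite{Fen94,Fen22}.

Chanda and Fenley \cite{CF24} gave the first quasigeodesic Anosov flows on manifolds with none of Thurston's geometries. These are generalized Franks--Williams flows \cite{FW80}. The pieces of the underlying manifolds are punctured torus bundles, glued by maps of a special kind. One would like to know how far such examples extend. This runs into a more basic problem: which $3$-manifolds carry an Anosov or a pseudo-Anosov flow at all, even after passing to a finite cover?

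The classical obstructions are the following. The manifold must be aspherical, and its fundamental group must have exponential growth \cite{PT72,Pat93}. If it is Seifert fibered, it must be commensurable with the unit tangent bundle of a hyperbolic surface \cite{Ghy84,Bru93}. Our main result says that, up to finite covers, there is no other obstruction to a pseudo-Anosov flow, and none to a quasigeodesic one. Anosov flows count as pseudo-Anosov throughout.

\begin{main}\label{A}
For a closed connected $3$-manifold $M$ the following are equivalent.
\begin{enumerate}
\item A finite cover of $M$ carries a pseudo-Anosov flow.
\item A finite cover of $M$ carries a uniformly quasigeodesic pseudo-Anosov flow.
\item $M$ is aspherical and is not modelled on $\EE^3$, $\mathrm{Nil}$ or $\HH^2\times\RR$.
\end{enumerate}
\end{main}

For geometric manifolds this follows from known results, above all Agol's virtual fibering theorem \cite{Ago13}. The new case is that of non-geometric manifolds. Those with a hyperbolic piece are virtually fibered \cite{PW18}, but the monodromy is reducible, so the suspension is not pseudo-Anosov. Some graph manifolds are not virtually fibered at all \cite{LW97}.

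The construction often gives Anosov flows. Call a finite volume hyperbolic $3$-manifold \emph{even} if it has a fibered finite cover such that every singularity of the monodromy, other than the punctures, has a number of prongs congruent to $2$ modulo $4$. In particular, a fibered hyperbolic manifold with all singularities at the punctures is even. Examples are the figure eight knot complement, the pieces used in \cite{CF24}, and the complement of the singular orbits of any pseudo-Anosov suspension which has such orbits.

\begin{main}\label{B}
Let $M$ be a closed, orientable, aspherical, non-geometric $3$-manifold whose hyperbolic JSJ pieces, if any, are even. Then a finite cover of $M$ carries a smooth, uniformly quasigeodesic Anosov flow.
\end{main}

The same operation removes the singularities of a suspension without changing the manifold.

\begin{main}\label{C}
Let $f$ be an orientation preserving pseudo-Anosov homeomorphism of a closed oriented surface of genus at least two. Suppose that at every singular point the number of prongs is $2$ modulo $4$, and that the first return map to that point fixes its prongs. Then the mapping torus of $f$ carries a smooth, uniformly quasigeodesic Anosov flow.
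\end{main}

For example, this applies to the sixth power of every orientation preserving pseudo-Anosov map of genus two with a single singularity. Other explicit Anosov flows on fibered hyperbolic manifolds were built by B\'eguin, Bonatti, Ma and Yu \cite{BBMY26}.

\begin{remark*}
We do not prove Theorem \ref{A} with ``Anosov'' in place of ``pseudo-Anosov''. That would follow from Theorems \ref{B} and \ref{C} if all finite volume hyperbolic $3$-manifolds were even, and we do not know whether they are.
\end{remark*}

\subsection*{Some ideas on the proof}
In a finite cover every hyperbolic piece fibers, and a blow up as in \cite{FW80} makes its suspension flow transverse to the boundary. This is not enough. The foliation induced on a boundary torus is a union of Reeb annuli, and its tangent line field has zero winding only along the slope of the closed leaves. Transverse line fields are homotopic, so two such pieces can be glued only when these slopes agree. Lifting to finite covers does not change the slopes.

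We make a different modification near each cusp. There the suspension flow is invariant under a circle action, and the quotient is a many-pronged saddle. We replace it by several ordinary saddles. Over some of them the new flow goes up, like the suspension, and over the others it goes down. Hyperbolicity survives if neighbouring saddles have opposite directions and the downward saddles are completely surrounded by upward ones. This can be arranged when the number of prongs is divisible by $4$. The new boundary torus can then be glued by any map. In a disc, the same count works for $4k+2$ prongs.

Circle bundles over saddles of alternating directions, with strong twisting between them, go back to Bonatti and Langevin \cite{BL94}, Barbot \cite{Bar98}, and Barbot and Fenley \cite{BF13}. On graph manifolds our flows are theirs. Attractors whose boundary orbits run in opposite directions were studied by Christy \cite{Chr93}, and were built with any entrance foliation, on manifolds not prescribed in advance, in \cite{BBY17}. What we add is a way to graft such saddles into a given suspension.

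An orbit can now go down for an arbitrarily long time, and can do so infinitely often. So the fibration no longer shows that orbits in a piece are quasigeodesic, as it does in \cite{CF24}. Instead we show that each downward passage turns by at least three quadrants around a cone point of the fiber. These cone points are therefore aligned in both of the trees dual to the foliations of the monodromy, and every competing path has to pay for the descents. This is Proposition \ref{key}. As in \cite{CF24}, we then combine estimates in single pieces, using that the lifted tori are undistorted.

\section{Preliminaries}

Flows are continuous and have no fixed points. We write $|\gamma|$ for the duration of an orbit segment $\gamma$. A flow on a closed manifold $M$ is \emph{uniformly quasigeodesic} if there is $C$ such that
$$|\gamma|\le C\,d(o,o')+C$$
for every orbit segment $\gamma$ in $\mt$ with ends $o,o'$. A linear bound in the other direction is automatic. The property does not depend on the length metric chosen on $M$, and it passes to finite covers.

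A smooth flow is \emph{Anosov} if $TM$ is the invariant direct sum of the flow direction, a uniformly contracted bundle and a uniformly expanded bundle. We use \emph{pseudo-Anosov} in the topological sense of \cite{BM25}: there are transverse stable and unstable foliations, which may have $p\ge3$ prongs along finitely many periodic orbits. A flow $\Phi$ is \emph{expansive} if for every $\epsilon'>0$ there is $\epsilon>0$ such that, whenever the orbits of $q$ and $\bar q$ stay $\epsilon$-close for all time after a reparametrization fixing $0$, we have $\bar q=\Phi_t(q)$ with $|t|<\epsilon'$.

\begin{theorem}[\cite{IM90,Pat93}; see also \cite{BM25}]\label{expansive}
An expansive flow on a closed $3$-manifold is pseudo-Anosov.
\end{theorem}

\begin{theorem}[\cite{SS,Doe87}]\label{SS}
Let $X$ be a nonsingular smooth vector field on a closed $3$-manifold, and let its flow act on $TM/\RR X$. Suppose that no nonzero vector has a bounded orbit. Suppose also that every fiber contains a vector with unbounded forward orbit and a vector with unbounded backward orbit. Then $X$ is Anosov.
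\end{theorem}

Indeed, by \cite{SS} a linear flow over a compact base without nonzero bounded orbits is hyperbolic over each minimal set. It is hyperbolic everywhere if the stable rank is the same over all minimal sets, and the second hypothesis makes this rank one. Hyperbolicity on $TM/\RR X$ implies the Anosov property by \cite{Doe87}.

We use geometrization freely, together with the following facts.

\begin{theorem}\label{top}
Every finite volume hyperbolic $3$-manifold is finitely covered by the mapping torus of a pseudo-Anosov map \cite{Ago13,Wis21,Thu98}. If $M$ is closed, orientable, aspherical and non-geometric, then:
\begin{enumerate}
\item $M$ has a finite cover whose JSJ pieces are hyperbolic or of the form $F\times S^1$ with $\chi(F)<0$. In this cover and in all further ones, the fibers of adjacent Seifert pieces are not isotopic \cite{AFW15}.
\item Given finite index subgroups of the fundamental groups of the JSJ pieces and tori, some finite index normal subgroup of $\pi_1(M)$ meets each of these groups inside the given subgroup \cite[Theorem A]{WZ10}.
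\item The lifts of the JSJ tori are uniformly quasi-isometrically embedded in $\mt$ \cite[Theorem 1.1]{KL98}.
\end{enumerate}
\end{theorem}

\subsection*{Organization of the article}
Section \ref{S2} treats geometric manifolds. In Section \ref{S3} we construct the flows and prove that they are pseudo-Anosov. Section \ref{S4} describes the metric, and Section \ref{S5} proves the quasigeodesic property and the three theorems. Section \ref{S6} discusses a question from \cite{CF24}.

\section{Flows on geometric manifolds}\label{S2}

\begin{proposition}\label{geometric}
In Theorem \ref{A}, (1) implies (3). If $M$ is geometric, then (3) implies (2).
\end{proposition}

\begin{proof}
The universal cover of a manifold with a pseudo-Anosov flow is $\RR^3$ \cite{FM01}. A pseudo-Anosov flow on a Seifert manifold is, up to finite covers, orbit equivalent to the geodesic flow of a hyperbolic surface \cite{Bru93}, \cite[Theorem A]{BF13}. The manifold is then modelled on $\widetilde{SL}_2(\RR)$. Hence (1) implies (3).

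A geometric manifold satisfying (3) is modelled on Sol, $\HH^3$ or $\widetilde{SL}_2(\RR)$. In the first two cases a finite cover carries the suspension of an Anosov or a pseudo-Anosov map. In the universal cover, the height of the fibration is a Lipschitz function which increases at unit speed along orbits, so the flow is uniformly quasigeodesic.

In the last case a finite cover is an oriented circle bundle with nonzero Euler number over a closed oriented hyperbolic surface $\Sigma$. The bundle with Euler number one covers both this bundle and $T^1\Sigma$. The geodesic flow is uniformly quasigeodesic, because the projection of the universal cover to $\HH^2$ is Lipschitz; see also \cite[Section 2]{CF24}.
\end{proof}

\section{Construction of the flows}\label{S3}

\subsection{Patterns of saddles}
Let $C_j$ be the cone obtained by gluing $2j$ quadrants $\{x,y\ge0\}$ cyclically along their axes. It carries the vector field $Y_0=x\partial_x-y\partial_y$. The $x$-axes are the unstable prongs and the $y$-axes are the stable prongs. For $0<\delta\le 1/10$ put
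$$D_j=\{x\le1,\ y\le1,\ xy\le\delta\}\subset C_j .$$
The boundary of $D_j$ consists of $j$ \emph{entrance arcs} in $\{y=1\}$, $j$ \emph{exit arcs} in $\{x=1\}$, and $2j$ \emph{lateral arcs} in $\{xy=\delta\}$. The lateral arcs are orbits. The region $D_2$ is an octagon containing an ordinary saddle.

Let $B$ be a compact connected orientable surface with corners, and let $Y$ be a smooth vector field on $B$ with these properties.
\begin{itemize}
\item Each boundary component is either a circle transverse to $Y$, called an \emph{entrance} or \emph{exit circle}, or is \emph{$j$-pronged} for some $j$. The latter means that on a collar, $Y$ is identified with $Y_0$ on a collar of $\partial D_j$ in $D_j$.
\item The zeros of $Y$ are saddles, locally isomorphic to $Y_0$ on $C_2$. Every other orbit either has both ends on $\partial B$, or is a separatrix joining a saddle to $\partial B$.
\item Every entrance or exit arc or circle meets a separatrix.
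\end{itemize}
The separatrices cut $B$ into \emph{strips} of parallel orbits. Each of the two sides of a strip is a lateral arc or passes through one saddle, and at least one side passes through a saddle. A strip is \emph{lateral} if one of its sides is a lateral arc.

\begin{definition}
A \emph{pattern} is such a pair $(B,Y)$, with a sign for each saddle and a common sign for the lateral arcs of each pronged component, such that the two sides of every strip have opposite signs.
\end{definition}

As a foliated germ, a collar of $\partial D_j$ is determined by the cyclic sequence of its arcs. So, after multiplying $Y$ by a positive function, any boundary component with that sequence of arcs and with convex corners is $j$-pronged, for any $\delta$ we like.

\begin{lemma}\label{patterns}\leavevmode
\begin{enumerate}
\item If $j\equiv2\pmod4$, there is a pattern on the disc with $j$-pronged boundary.
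\item If $j\equiv0\pmod 4$, there is a pattern on the annulus with one $j$-pronged boundary component and one entrance circle. The same holds with an exit circle.
\item Let $F$ be compact, connected and orientable, with $\chi(F)<0$, and split its boundary circles into two nonempty families. Every finite cover of the mod $2$ homology cover of $F$ has a pattern whose entrance and exit circles lie over the first and the second family.
\item An exit circle of a pattern can be glued to an entrance circle of another pattern, by a diffeomorphism in any given isotopy class, so that the union is a pattern.
\end{enumerate}
\end{lemma}

\begin{proof}
Take copies of the octagon $D_2$, give each a sign, and glue some of their lateral arcs in pairs, respecting the direction of the flow. Smooth the vector field along the seams, and declare the free lateral arcs negative. The sign condition holds if glued octagons have opposite signs and every free arc belongs to a positive octagon. A pronged component with $2j$ free arcs is $j$-pronged.

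Consider the following move. Glue a negative octagon to a free arc, and glue three positive octagons to its other three lateral arcs. This preserves the topology of the surface. It replaces one free arc by nine, so it increases $j$ by $4$. Starting with one positive octagon gives (1).

For (2), take one positive and one negative octagon, and choose an entrance arc in each. Glue the two lateral arcs adjacent to the first entrance arc to the two adjacent to the second. The result is an annulus in which the chosen arcs form an entrance circle. Glue a positive octagon to each of the two remaining lateral arcs of the negative one. The other boundary component now has $2+3+3=8$ free arcs, so $j=4$. The move gives the other multiples of $4$, and reversing time gives an exit circle.

For (3), take a Morse function $F\to[0,1]$ with only saddles, equal to $0$ on the first family and to $1$ on the second. Take a gradient-like field which is standard near its zeros and has no saddle connection. Each boundary circle meets a separatrix, since $F$ is not an annulus. The graph with one vertex for each saddle and one edge across each strip is a spine of $F$. It becomes bipartite in the mod $2$ homology cover, and the bipartition gives the signs. Patterns lift to finite covers.

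For (4), the separatrices meet each of the two circles in an even number of points, with alternating signs. Choose the gluing so that all points of the second circle fall between two consecutive points of the first, and so that the signs still alternate. No saddle connection is created. Each new strip lies between two consecutive points, so its sides have opposite signs.
\end{proof}

\begin{lemma}\label{turn}
In the universal cover of a pattern, suppose that an orbit joins an entrance arc to an exit arc, and that these two arcs are adjacent to a common lateral arc. Then the orbit lies in a lateral strip.
\end{lemma}

\begin{proof}
The orbit and the lateral arc are two sides of a rectangle, which the flow enters along a third side and leaves along the fourth. The indices of the zeros in it sum to $0$, so it contains no saddle. Hence it meets no separatrix.
\end{proof}

\subsection{Suspensions and their axes}\label{axes}
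Let $f$ be an orientation preserving pseudo-Anosov map of an oriented surface, possibly with punctures. Let $(u,s)$ be local flat coordinates along its unstable and stable foliations. On the mapping torus, parametrize the height $t$ so that the suspension flow is $\partial_t$ and the singular Sol metric of \cite{CT07} is
\begin{equation}\label{sol}
e^{2t}du^2+e^{-2t}ds^2+dt^2 .
\end{equation}
An \emph{axis} is a cusp or a singular orbit. Center $(u,s)$ at an axis and put $x=e^tu$, $y=e^{-t}s$. In these coordinates the flow is $Y_0+\partial_t$.

Consider the universal cover of a deleted neighbourhood of the axis. The deck group $\ZZ^2$ acts by shifting the bi-infinite sequence of unstable prongs and translating $t$. Let $j$ be the least positive shift which occurs, and call it the \emph{index} of the axis. Let $\rho$ be the least positive translation which occurs with no shift. Translation in $t$, with $x,y$ fixed, defines a free action of $\RR/\rho\ZZ$ near the axis. It commutes with the flow, and the quotient is $Y_0$ on a deleted neighbourhood of the apex of $C_j$. For a singular orbit whose prongs are fixed by the first return map, $j$ is the number of prongs, and a neighbourhood of the orbit is a neighbourhood of the apex times $\RR/\rho\ZZ$.

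\subsection{Choice of the finite cover}

\begin{definition}
A closed oriented $3$-manifold is \emph{prepared} if it is hyperbolic, or aspherical and non-geometric, and its JSJ tori are co-oriented so that each piece is of one of two kinds:
\begin{itemize}
\item $F\times S^1$, where $\chi(F)<0$ and $F$ has a pattern whose boundary consists of entrance and exit circles agreeing with the co-orientations;
\item a pseudo-Anosov mapping torus in which every cusp has index divisible by $4$.
\end{itemize}
The \emph{marked} axes are the cusps, together with the singular orbits which have $2$ modulo $4$ prongs, all fixed by the first return map.
\end{definition}

\begin{proposition}\label{cover}
Every closed, aspherical, non-geometric $3$-manifold has a prepared finite cover. Under the hypothesis of Theorem \ref{B}, there is one in which all axes are marked.
\end{proposition}

\begin{proof}
Pass to an orientable cover as in Theorem \ref{top}(1). By Theorem \ref{top}(2), we may assume that every hyperbolic piece fibers and every Seifert piece has at least two boundary tori. In the setting of Theorem \ref{B} we use the fibrations given by evenness. Finite covers do not change the numbers of prongs away from the punctures.

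A finite graph can be oriented so that the incoming and outgoing degrees at each vertex differ by at most one. To see this, join the odd vertices in pairs and follow an Euler circuit. Applied to the JSJ graph, this co-orients the tori so that each Seifert piece has both entrance and exit tori.

Now use Theorem \ref{top}(2) again, to find a regular cover with three properties.
\begin{itemize}
\item The base of each Seifert piece covers the mod $2$ homology cover of the old base.
\item The group of each JSJ torus lies in $4\ZZ^2$, where $\ZZ^2$ is the group of the old torus.
\item Each hyperbolic piece covers the mapping torus of a power of the old monodromy which fixes all singular points and prongs.
\end{itemize}
The first property gives the patterns, by Lemma \ref{patterns}(3). The second makes the index of every cusp divisible by $4$. The third ensures that every singular orbit with $2$ modulo $4$ prongs is marked.
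\end{proof}

\subsection{Construction of the flow}\label{flow}
Let $M$ be prepared. Rescale the flat structures so that the regions $\{x,y\le2\}$ around the marked axes are embedded and disjoint, and meet no other axis. The \emph{tube} of a marked axis of index $j$ is the part of the mapping torus lying over $D_j$. The closure of the complement of the tubes is the \emph{suspension region}.

Replace the tube of each marked singular orbit by $B\times S^1$, where $B$ is the disc of Lemma \ref{patterns}(1), matching the product structures on the boundary. Replace the tube of each cusp by a \emph{collar} $B\times S^1$, where $B$ is the annulus of Lemma \ref{patterns}(2) which agrees with the co-orientation of the JSJ torus. Here $S^1=\RR/\ZZ$ has coordinate $\theta$. The gluings respect the circle actions, with $\theta$ increasing with $t$, and the lateral arcs are negative. In this way we recover each hyperbolic piece as a compact manifold.

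Each JSJ torus now has two circle fibrations. Call it a \emph{crossing torus} if their fibers are not isotopic. In that case isotope the gluing so that both circle actions are linear.

If the fibers are isotopic, then at least one side is a collar. Reverse $\theta$ and all the signs on this collar if necessary, so that the fiber orientations agree. Isotope the gluing to an equivariant map over the diffeomorphism of Lemma \ref{patterns}(4), and merge the two sides. A collar meets only one JSJ torus, so each merger joins two distinct patterns.

Thus $M$ is the union of the suspension region and finitely many \emph{blocks} $B\times S^1$, which meet each other only along crossing tori. Each base $B$ carries a pattern. It is a disc, or an annulus with at least one pronged boundary component, or has $\chi(B)<0$. Along a pronged component, $\theta$ increases with $t$ exactly when the lateral arcs are negative.

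On each block consider the vector field
$$X=Y+h\,\partial_\theta .$$
Here $h\colon B\to\RR$ is smooth, is equal to $\pm1$ near a saddle of sign $\pm$, and makes $X$ equal to the suspension field near the pronged boundary. Use flow boxes to define the smooth structure across the crossing tori. Then these fields and the suspension field define a flow on $M$, smooth away from the unmarked singular orbits. Over each saddle there is a hyperbolic periodic orbit, which we call a \emph{saddle orbit}.

Orbits enter and leave a block through crossing tori and through the annuli over the entrance and exit arcs. On each of these surfaces we use local coordinates $(r,\vartheta)$ in which the circle action of the block is translation in $\vartheta$. On an entrance annulus, $r=x\in[-\delta,\delta]$ is taken with a sign, and $\vartheta=\pm t/\rho$. On an exit annulus, $r=y$ and $\vartheta=\pm t/\rho$. On a crossing torus we use linear coordinates, fixed independently of $\delta$. Over each strip, the map from entrance to exit has the form
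$$(r,\vartheta)\longmapsto(\varphi(r),\ \vartheta+\tau(r)).$$
Near a lateral arc the flow is the suspension. There $|\varphi'|=1$, and the height $t$ increases by $\log(1/|r|)$. We extend the annuli and the lateral strips into the suspension region, up to $|r|=2\delta$.

Let $\rho_0\ge 1$ bound all the periods $\rho$, and put $\Lambda=1/(5\rho_0\delta)$.

\begin{lemma}\label{twist}
The functions $h$ can be chosen so that, on every extended strip, $\tau$ increases from the negative side to the positive side and
\begin{equation}\label{strong}
|\tau'|\ge\Lambda\,(1+|\varphi'|).
\end{equation}
In particular, an orbit which crosses a block over a lateral strip gains height at least $\log(1/\delta)$.
\end{lemma}

\begin{proof}
Start with any $h$ as above. Suppose that $r=0$ corresponds to a side through a saddle of sign $\pm$. The product of the local coordinates at the saddle is constant on orbits, and it is a smooth function of $r$ with a simple zero. So $\varphi$ extends smoothly to $r=0$, and $\tau$ is $\pm\log(1/|r|)$ plus a smooth function. Near a lateral side, and on the extension, we have $|\tau'|\ge1/(2\rho_0\delta)>2\Lambda$. There $\tau$ varies in the required direction, by the sign convention for lateral arcs.

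Hence the conclusion holds near both sides of the strip. Moreover $\varphi'$ is bounded, and $\tau$ is unbounded near at least one side. So we can change $\tau$ on a compact subinterval of the unextended strip to make the conclusion hold everywhere. This change is realized by adding to $h$ a function compactly supported in the interior of the strip.

The height gain equals $\log(1/\delta)$ on a lateral arc and increases away from it. This gives the last statement.
\end{proof}

Call the resulting flow $\Phi$.

\subsection{Hyperbolicity}

\begin{proposition}\label{hyp}
If $\delta$ is small enough, then $\Phi$ is pseudo-Anosov. If moreover all axes are marked, then $\Phi$ is a smooth Anosov flow.
\end{proposition}

\begin{proof}
We attach an unstable size $U$ and a stable size $S$ to a pair of nearby points $q,\bar q$. In or near the suspension region, put
$$U=e^{t(q)}|\Delta u|,\qquad S=e^{-t(q)}|\Delta s|.$$
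Here $|\Delta u|$ and $|\Delta s|$ are the transverse measures between the local leaves of the suspension through $q$ and $\bar q$. They make sense near unmarked singular orbits too. Following the suspension flow for time $T$ multiplies $U$ by $e^T$ and $S$ by $e^{-T}$. For points on a crossing torus, let $U$ be $|\Delta r|$ for the next block, and let $S$ be $|\Delta r|$ for the previous block. These two coordinates are independent. In both cases, $U=S=0$ only if the points lie on the same local orbit.

On an entrance annulus we have $U=|x-\bar xe^{t-\bar t}|$ and $S=|1-e^{\bar t-t}|$, with $|\bar x|\le2\delta$. So for close points on any entrance surface,
\begin{equation}\label{in}
U\le|\Delta r|+8\delta S,\qquad|\Delta\vartheta|\le K(U+S),
\end{equation}
where $K$ does not depend on $\delta$. Denoting quantities at an exit surface by primes, we likewise have $S'\le|\Delta r'|+8\delta U'$ and $|\Delta\vartheta'|\le K(U'+S')$.

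Suppose that two orbits stay close while crossing a block over the same extended strip. Integrating \eqref{strong} gives $\Lambda(|\Delta r|+|\Delta r'|)\le|\Delta\vartheta|+|\Delta\vartheta'|$. Therefore
$$U+S'\le(8\delta+K/\Lambda)(U+S+U'+S').$$
Fix $\delta$ so that $8\delta+K/\Lambda\le1/5$. Then $4(U+S')\le S+U'$, and so
\begin{equation}\label{cone}
U\ge S\ \Longrightarrow\ U'\ge 3U+4S',\qquad\quad S'\ge U'\ \Longrightarrow\ S\ge3S'+4U .
\end{equation}

Now let two orbits stay $\epsilon$-close for all time, with $\epsilon$ very small. While the first is in the suspension region, the second also follows the suspension flow. When the first enters a block, the second crosses the same extended entrance surface nearby. Orbits on opposite sides of a stable separatrix leave along different unstable separatrices, and an orbit over a stable separatrix never leaves. So the two orbits enter over the same extended strip or over the same separatrix.

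If the first orbit is a saddle orbit, the second coincides with it, by hyperbolicity of that orbit. Otherwise $U$ and $S$ are defined at some moment. Suppose that $U\ge S$ and $U>0$ at that moment. By \eqref{cone} these inequalities persist in the future. Also $U$ is at least tripled by each block crossing, and grows exponentially in the suspension region. Since $U$ stays bounded, both orbits eventually enter a block over the same stable separatrix. There $\Delta r=0$, so \eqref{in} gives $U\le8\delta S$, a contradiction. Reversing time excludes $S\ge U$ with $S>0$. Hence $U=S=0$. Thus $\Phi$ is expansive, and Theorem \ref{expansive} applies.

If all axes are marked, then $X$ is smooth. The infinitesimal versions of $U$ and $S$ are defined for vectors of $TM/\RR X$, and satisfy the same inequalities. Where they are defined, $U+S$ is uniformly comparable with the norm. Take a nonzero vector with $U\ge S$. Either $U$ tends to infinity in the future, or the vector arrives over a stable separatrix with $dr\ne0$. In the second case it is transverse to the weak stable manifold of a saddle orbit. In both cases its forward orbit is unbounded. Similarly, a nonzero vector with $S\ge U$ has unbounded backward orbit. As the saddle orbits are hyperbolic, Theorem \ref{SS} applies.
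\end{proof}

\section{The metric on the chambers and on the blocks}\label{S4}

From now on $\delta$ and $\Phi$ are fixed. The letter $C$ denotes constants which depend only on the construction, and may change from line to line.

A \emph{chamber} is a component of the suspension region together with its adjacent blocks over discs. We identify it with the original mapping torus minus the interiors of the cusp tubes, and give it the metric \eqref{sol}. On the other blocks we take any Riemannian metrics. This defines a length metric on $M$. A \emph{wall} is a lift to $\mt$ of a crossing torus or of a boundary torus of a chamber. Walls are disjoint separating planes, at a definite distance from each other. They are parallel to lifts of JSJ tori, so they are uniformly bi-Lipschitz embedded by Theorem \ref{top}(3).

\subsection{Chambers}
Fix a chamber with at least one marked axis. Let $\OO$ be the metric completion of the universal cover of its flat fiber. This is a CAT(0) space, in which the punctures give cone points of infinite angle. A point of $\OO$ is \emph{marked} if it corresponds to a marked axis. The lifted chamber is $\OO\times\RR$ minus the interiors of the lifted cusp tubes.

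Collapsing the stable leaves gives a map $u\colon\OO\to T_u$ onto an $\RR$-tree. Collapsing the unstable leaves gives $s\colon\OO\to T_s$. A stable leaf and an unstable leaf meet at most once.

The prongs at a marked point $p$ are rays which cut $\OO$ into \emph{quadrants}. The \emph{sector} of a prong is the interior of the union of the two closed quadrants adjacent to it. The sectors of the unstable prongs are the preimages of the components of $T_u\setminus\{u(p)\}$. The sectors of the stable prongs are the preimages of the components of $T_s\setminus\{s(p)\}$. Two distinct prongs at $p$ have disjoint sectors unless they are adjacent.

\begin{lemma}\label{metric}\leavevmode
\begin{enumerate}
\item Let a path in $\OO\times\RR$ have length $\ell$ and extreme heights $t_{\min},t_{\max}$. The distances between its ends in the two trees satisfy
$$\Delta u\le\ell e^{-t_{\min}},\qquad\Delta s\le\ell e^{t_{\max}},\qquad\Delta u\,\Delta s\le\ell^2e^\ell .$$
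\item There is $A\ge1$ with the following property. If two stable leaves at distance $\Delta u$ both meet two unstable leaves at distance $\Delta s$, then $\Delta u\,\Delta s\le A$.
\item A path of length $\ell$ which avoids the interior of the tube of $p$ has its ends at most $C\ell+C$ quadrants apart, as seen from $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) follows from \eqref{sol} and $t_{\max}-t_{\min}\le\ell$.

In (2), the four leaves bound a quadrilateral. By Gauss--Bonnet it is a Euclidean rectangle with no cone point inside. A lift of a power of the monodromy takes it to a rectangle with the same area and bounded aspect ratio. Every point of $\OO$ is at bounded distance from a marked point, so the area is bounded.

For (3), measure distances in the flat metric at a given height. A point outside the tube is at distance at least $\sqrt\delta$ from $p$, and adjacent prongs meet at a right angle. By CAT(0) comparison, a point of one prong outside the tube is at distance at least $\sqrt\delta$ from the next prong. Along a path of length at most one, the flat metric changes by a factor at most $e$. So crossing a quadrant takes a definite length.
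\end{proof}

\subsection{Blocks}

\begin{lemma}\label{block}
Let $\widetilde B\times\RR$ be a lifted block.
\begin{enumerate}
\item An orbit segment $\gamma$ in it projects to an arc of length at most $C$ in $\widetilde B$, and $|\gamma|\le C|\Delta\theta|+C$. If both ends of $\gamma$ lie on the same lifted pronged boundary component, then $|\gamma|\le C|\Delta t|+C$.
\item Suppose $\chi(B)<0$. Let $\lambda$ be a boundary line of $\widetilde B$, and let $Z$ be a point or another boundary line. Two paths of length at most $\ell$ from $\lambda$ to $Z$ start within distance $C\ell+C$ of each other along $\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
There are no saddle connections. So the saddles have small neighbourhoods such that each orbit of $Y$ meets at most one of them, during a single time interval. The time spent outside these neighbourhoods is bounded, and inside one of them $h$ is constantly $1$ or $-1$. This gives the first two bounds. Along a lifted pronged boundary, $\theta$ differs from $\pm t/\rho$ by a Lipschitz function of the base point, which gives the third.

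For (2), $B$ is bi-Lipschitz to a hyperbolic surface with geodesic boundary. Nearest point projection to $\lambda$ is then Lipschitz, and it sends $Z$ to a set of bounded diameter.
\end{proof}

\section{Analysis of the flow lines}\label{S5}

We work in $\mt$. An \emph{excursion} is a crossing of a lifted block which begins and ends on the same boundary component. That component is necessarily pronged. A \emph{chamber segment} is an orbit segment made of arcs in the suspension region and of excursions. All its suspension arcs lie in one lifted chamber.

\subsection{Flow lines in a chamber}
The next statement says that chamber segments are quasigeodesic, and that they leave and approach tubes efficiently.

\begin{proposition}\label{key}
Let $\gamma$ be a chamber segment from $o$ to $o'$. Let $c$ be a path of length $\ell$ in the same lifted chamber, from $z$ to $z'$. Assume that:
\begin{itemize}
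\item either $z=o$, or $o$ is on an exit annulus of a lifted tube and $z$ is on the boundary of that tube;
\item either $z'=o'$, or $o'$ is on an entrance annulus of a lifted tube and $z'$ is on the boundary of that tube.
\end{itemize}
Then
$$|\gamma|+d(z,o)+d(z',o')\le C\ell+C,$$
where the two distances are measured along the boundaries of the tubes. If the second alternative holds at both ends, the two tubes are distinct.
\end{proposition}

\begin{proof}
If there is no marked axis, then $\gamma$ is vertical and $|\gamma|\le\ell$. So assume there is one. Call an end \emph{attached} if we use the second alternative there. At an attached end, extend $c$ horizontally to the axis of the tube. This adds a bounded length, and we still write $\ell$ for the total.

A \emph{turn} is an excursion over a strip which is not lateral. Let $p_1,\dots,p_n\in\OO$ be the marked points at which the successive turns of $\gamma$ occur. Let $t_k^-$ and $t_k^+$ be the heights at which the $k$-th turn begins and ends, and define its \emph{drop} by
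$$d_k=\max(0,\ t_k^--t_k^+).$$
Put $t_0^+=t(o)$ and $t_{n+1}^-=t(o')$. Let $p_0$ and $p_{n+1}$ be the projections to $\OO$ of the ends of the extended path $c$.

The turns cut $\gamma$ into \emph{runs} $\gamma_0,\dots,\gamma_n$. A run consists of vertical arcs and lateral excursions, and each lateral excursion gains height at least $\log(1/\delta)>1$. Thus $t_{k+1}^-\ge t_k^+$, and Lemma \ref{block}(1) gives $|\gamma_k|\le C(t_{k+1}^--t_k^+)$. The same lemma bounds the duration of a turn by $C|t_k^+-t_k^-|+C$. Adding these bounds,
\begin{equation}\label{duration}
|\gamma|\le C\Big(t(o')-t(o)+2\sum_{k=1}^nd_k+n\Big).
\end{equation}

\medskip\noindent\textbf{Step 1: the points $p_k$ are aligned in both trees.}
Let $F_k$ be the sector of the unstable prong through whose exit annulus $\gamma$ leaves the tube of $p_k$. Let $P_k$ be the sector of the stable prong through whose entrance annulus it enters that tube. These are defined for $1\le k\le n$. We also have $F_0$ or $P_{n+1}$ when the corresponding end is attached. By Lemma \ref{turn}, the two prongs of a turn are not adjacent, so
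\begin{equation}\label{disjoint}
F_k\cap P_k=\emptyset\qquad(1\le k\le n).
\end{equation}

Let $a_k$ be the distance from $u(p_k)$ to $u(p_{k+1})$, and let $b_k$ be the distance from $s(p_k)$ to $s(p_{k+1})$. We claim that, whenever the sector involved is defined,
\begin{equation}\label{run}
p_{k+1}\in F_k,\quad a_k\ge\tfrac12e^{-t_k^+};\qquad\qquad p_k\in P_{k+1},\quad b_k\ge\tfrac12e^{t_{k+1}^-}.
\end{equation}

At the start of $\gamma_k$ we have $x=1$. So $u$ is at distance $e^{-t_k^+}$ from $u(p_k)$, in the component corresponding to $F_k$. On vertical arcs $u$ is constant. A lateral excursion which begins at height $t$ enters with $|x|\le\delta$, and leaves with $x=1$ at height at least $t+\log(1/\delta)$. It therefore moves $u$ by at most $2\delta e^{-t}$. These bounds decrease by a factor at most $\delta$ from one lateral excursion to the next. Finally, passing from the end of $\gamma_k$ to $p_{k+1}$ moves $u$ by at most $\delta e^{-t_k^+}$. The total displacement is at most
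$$\Big(\frac{2\delta}{1-\delta}+\delta\Big)e^{-t_k^+}\le\tfrac12e^{-t_k^+}.$$
This proves the first half of \eqref{run}. The second half follows by reversing time.

By \eqref{disjoint} and \eqref{run}, for $1\le k\le n$ the sector $F_k$ contains $p_{k+1}$ and does not contain $p_{k-1}$. So $u(p_0),\dots,u(p_{n+1})$ lie in this order on a geodesic of $T_u$. Likewise $s(p_0),\dots,s(p_{n+1})$ lie in this order on a geodesic of $T_s$. In particular the ends of $c$ are at distances $\sum a_k$ and $\sum b_k$ in the two trees. If the initial end is attached, then $p_{n+1}\in F_0$. This proves the last assertion of the proposition.

\medskip\noindent\textbf{Step 2: the ends.}
Suppose the initial end is attached. By \eqref{run} and Lemma \ref{metric}(1), the lowest height of $c$ is at most $t(o)+\log(2\ell)$. If $P_1$ is defined, then $b_0\ge\frac12e^{t(o)}$, so the highest height of $c$ is at least $t(o)-\log(2\ell)$. If $P_1$ is not defined, then $n=0$ and $z'=o'$, so $t(z')\ge t(o)$. In all cases $|t(z)-t(o)|\le C\ell+C$.

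For a singular orbit this already gives $d(z,o)\le C\ell+C$. For a cusp, the part of $c$ after $z$ avoids the interior of the tube of $p_0$ and ends over $F_0$. By Lemma \ref{metric}(3), the points $z$ and $o$ are at most $C\ell+C$ quadrants apart, and the same bound follows. The other end is symmetric. Consequently $t(o')-t(o)\le C\ell+C$.

By \eqref{duration}, it remains to show that
\begin{equation}\label{goal}
n+\sum_{k=1}^nd_k\le C\ell+C .
\end{equation}
From \eqref{run} we get
\begin{equation}\label{ab}
a_kb_k\ge\tfrac14\quad(1\le k<n),\qquad d_k\le\log^+(4b_{k-1}a_k)\quad(1\le k\le n).
\end{equation}
Lemma \ref{metric}(1), applied to all of $c$, bounds any single drop by $C\ell+C$. So we may assume $n\ge2$ and ignore $d_1$ and $d_n$.

\medskip\noindent\textbf{Step 3: linked turns.}
Identify the segment $[u(p_1),u(p_n)]$ with a real interval. Let $\xi\colon\OO\to\RR$ be $u$ followed by nearest point projection to this segment. Define $\eta$ in the same way using $s$. The values $\xi_k=\xi(p_k)$ and $\eta_k=\eta(p_k)$ increase strictly for $1\le k\le n$, and
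$$F_k=\{\xi>\xi_k\}\quad(1\le k<n),\qquad P_k=\{\eta<\eta_k\}\quad(1<k\le n).$$
Along $c$, the pair $(\xi,\eta)$ goes from $(\xi_1,\eta_1)$ to $(\xi_n,\eta_n)$.

Say that indices $k<m$ in $\{1,\dots,n\}$ are \emph{linked} if $F_k\cup P_m\ne\OO$. In that case the stable leaf $\lambda$ of $p_k$ meets the unstable leaf $\mu$ of $p_m$, where a leaf includes all its prongs. Indeed, otherwise $\lambda\subset P_m$ and $\mu\subset F_k$. The connected set $\OO\setminus F_k$ would then contain $\lambda$ and miss $\mu$, so it would lie in $P_m$.

If $k,m$ are linked and $k<j<m$, then $k,j$ are linked, and so are $j,m$. Hence the stable leaves of $p_k$ and $p_j$ both meet the unstable leaves of $p_j$ and $p_m$. By Lemma \ref{metric}(2),
\begin{equation}\label{area}
(\xi_j-\xi_k)\,b_j\le(\xi_j-\xi_k)(\eta_m-\eta_j)\le A .
\end{equation}

\medskip\noindent\textbf{Step 4: cutting the path.}
Put $k_{-1}=k_0=1$. If $k_i<n$, let $k_{i+1}$ be the first index after $k_i$ which is not linked to $k_i$, or $n$ if there is none. The process ends with $k_g=n$.

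For $0<i<g$, let $q_i$ be the first point of $c$ where $\eta=\eta_{k_i}$. Before $q_i$ the path lies over $P_{k_i}$. So $\xi(q_i)\le\xi_{k_i}$, by \eqref{disjoint} and continuity. Since $k_{i-1}$ and $k_i$ are not linked, we also have $\xi(q_i)>\xi_{k_{i-1}}$. Let $q_i$ be the initial point of $c$ for $i\le0$, and the final point for $i\ge g$.

For $0\le i<g$, let $\ell_i$ be the length of $c$ between $q_{i-1}$ and $q_{i+2}$, and put
$$W_i=(\xi_{k_{i+1}}-\xi_{k_{i-1}})(\eta_{k_{i+1}}-\eta_{k_{i-1}}).$$
Then $\sum\ell_i\le3\ell$. Between $q_{i-1}$ and $q_{i+2}$, the functions $\xi$ and $\eta$ change by at least the two factors of $W_i$. So \eqref{ab} and Lemma \ref{metric}(1) give $\frac14\le W_i\le\ell_i^2e^{\ell_i}$. In particular $\ell_i\ge1/3$, and therefore
\begin{equation}\label{W}
\log2\le\log(8W_i)\le C\ell_i .
\end{equation}

\medskip\noindent\textbf{Step 5: each group of turns is paid for.}
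Fix $i$. Put $k=k_i$, $m=k_{i+1}-1$ and $w_j=\xi_j-\xi_k$. Either $m=k$, or $k$ and $m$ are linked. By \eqref{ab},
$$\frac{w_{m+1}}{w_{k+1}}=\frac{w_{m+1}}{a_k}\le4b_kw_{m+1}\le4W_i .$$
For $k<j<m$, the inequalities \eqref{ab} and \eqref{area} give $a_j\ge w_j/(4A)$. That is, $w_{j+1}\ge(1+\frac1{4A})w_j$. It follows that
$$k_{i+1}-k_i\le C\log(8W_i).$$

For $k+2\le j\le m$ we have $b_{j-1}\le A/w_{j-1}$ and $a_j\le w_{j+1}$. So
$$d_j\le\log(4A)+\log(w_{j+1}/w_{j-1}).$$
The second terms telescope, and their sum is at most $2\log(4W_i)$. The remaining indices $j\in\{k,k+1\}$ with $1<j\le m$ satisfy $d_j\le\log(4W_i)$, by \eqref{ab}.

Hence the number of turns in the group and the sum of their drops, omitting $d_1$, are at most $C\log(8W_i)$. Summing over $i$ and using \eqref{W} proves \eqref{goal}.
\end{proof}

\subsection{Quasigeodesic behavior in the whole manifold}

\begin{theorem}\label{qg}
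The flow $\Phi$ is uniformly quasigeodesic.
\end{theorem}

\begin{proof}
Let $\gamma$ be an orbit segment in $\mt$. Cut it at points $o_1,\dots,o_N$ into pieces $\gamma_0,\dots,\gamma_N$, each a maximal chamber segment or a remaining visit to a single lifted block. Let $o_0$ and $o_{N+1}$ be its ends. Assume for the moment that these ends do not lie inside blocks over discs. Then each $o_i$ with $1\le i\le N$ lies on a wall $\Pi_i$.

Consecutive walls are distinct. For a chamber segment this is part of Proposition \ref{key}. For a visit to a block it holds because the visit is not an excursion. So $\Pi_1,\dots,\Pi_N$ is a reduced path in the tree dual to the walls, and each $\Pi_i$ separates $o_0$ from $o_{N+1}$.

Take a shortest path from $o_0$ to $o_{N+1}$. Replace its part between the first and last points on each $\Pi_i$ by a path in $\Pi_i$. Do the same whenever it leaves the chain of regions visited by $\gamma$ through another wall. Since walls are uniformly bi-Lipschitz embedded, the new path has length
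$$\ell\le C\,d(o_0,o_{N+1})+C.$$
It is cut by points $z_i\in\Pi_i$ into arcs of lengths $\ell_0,\dots,\ell_N$, and the $i$-th arc lies in the chamber or block of $\gamma_i$. Distinct walls are a definite distance apart, so $N\le C\ell+C$.

Let $e_i$ be the distance from $z_i$ to $o_i$ in $\Pi_i$, and put $e_0=e_{N+1}=0$. If $\Pi_i$ bounds a chamber, Proposition \ref{key} gives $e_i\le C(\ell_{i-1}+\ell_i)+C$.

Suppose instead that $\Pi_i$ covers a crossing torus. Consider the block $\widetilde B\times\RR$ which contains $\gamma_i$, and its base coordinate $r$ on $\Pi_i$. The projection of $\gamma_i$ to $\widetilde B$ has bounded length. If $\chi(B)<0$, Lemma \ref{block}(2) gives
$$|r(z_i)-r(o_i)|\le C\ell_i+C .$$
If $B$ is an annulus, then $\widetilde B$ is a band of bounded width, and we get
$$|r(z_i)-r(o_i)|\le C(\ell_i+e_{i+1})+C .$$
In this case either $i=N$ or $\Pi_{i+1}$ bounds a chamber, so $e_{i+1}$ has already been estimated. The same bounds hold for the block on the other side of $\Pi_i$. The two base coordinates are independent linear functions on $\Pi_i$, so together they bound $e_i$. Each $\ell_j$ is used a bounded number of times, and hence
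$$\sum_ie_i\le C\ell+C .$$

By Proposition \ref{key} for chambers, and Lemma \ref{block}(1) for blocks,
$$|\gamma_i|\le C(e_i+\ell_i+e_{i+1})+C .$$
Summing gives $|\gamma|\le C\,d(o_0,o_{N+1})+C$.

It remains to treat ends inside blocks over discs. If all of $\gamma$ lies in one such block, the bound follows from Lemma \ref{block}(1), since the chamber is undistorted and $t$ is Lipschitz on it. Otherwise, suppose that $o_0$ lies in such a block. Let $\Pi_1$ be its boundary cylinder, and choose $z_1\in\Pi_1$ at bounded distance from $o_0$. Start the comparison path with a bounded detour to $z_1$. Proposition \ref{key} bounds $e_1$, and the argument is unchanged. The other end is treated in the same way.
\end{proof}

\begin{proof}[Proof of Theorems \ref{A}, \ref{B} and \ref{C}]
By Proposition \ref{hyp} and Theorem \ref{qg}, every prepared manifold carries a uniformly quasigeodesic pseudo-Anosov flow. This flow is smooth and Anosov if all axes are marked.

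Proposition \ref{cover} now gives Theorem \ref{B}. It also gives the implication (3)$\Rightarrow$(2) of Theorem \ref{A} for non-geometric manifolds. The implication (2)$\Rightarrow$(1) is trivial, and the rest is Proposition \ref{geometric}. Finally, the mapping torus in Theorem \ref{C} is prepared, with no JSJ torus, and all its axes are marked.
\end{proof}

\section{Comments on the flows and a question}\label{S6}

A non-geometric Haken manifold with a hyperbolic piece has a metric of nonpositive curvature \cite{Lee95}. In the last section of \cite{CF24}, Chanda and Fenley ask whether the lifted weak stable leaves of their flows extend continuously to a boundary at infinity of $\mt$. They note that the question is relevant to quasigeodesic Anosov flows on nonpositively curved manifolds in general. For the visual boundary, our flows show that the quasigeodesic property is not enough.

\begin{proposition}
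Suppose that $\Phi$ is Anosov, that there is a crossing torus, and that $M$ has a metric of nonpositive curvature. Then for some weak stable leaf $L\subset\mt$, the inclusion has no continuous extension $L\cup S^1(L)\to\mt\cup\partial_\infty\mt$. Here $S^1(L)$ is the Gromov boundary of $L$, and $\partial_\infty\mt$ is the visual boundary.
\end{proposition}

\begin{proof}
Let $\Pi$ be a lift of the crossing torus. Let $\lambda\subset\Pi$ be a fiber of the next block lying over a stable separatrix. It is contained in a weak stable leaf $L$.

The line $\lambda$ crosses all the fibers of the previous block in $\Pi$. Let $q_1,q_2,\dots$ be consecutive points of $\lambda$ lying over unstable separatrices of that block. The backward orbit of $q_n$ is asymptotic to a lifted saddle orbit. These lifts are all invariant under the deck transformation $g$ given by the fiber of the previous block, and their directions alternate. So in $\mt$ the backward orbits converge alternately to the two ends of an axis of $g$.

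In $L$, the backward ideal points of the orbits vary monotonically along the transversal $\lambda$. So the backward ideal points of the $q_n$ converge in $S^1(L)$. A continuous extension would send this convergent sequence to one which alternates between two distinct points.
\end{proof}

The hypotheses hold, for example, on a finite cover of any manifold obtained by gluing two figure eight knot complements so that the circle fibers of Subsection \ref{axes} have different slopes. The proposition does not apply to the flows of \cite{CF24}, where these slopes agree.

\subsection*{A further question}
The congruence in Theorems \ref{B} and \ref{C} is forced by our method. In a pattern on the disc with negative lateral arcs, the strips join the saddles in a tree whose negative vertices all have valence four. With $k$ negative vertices there are $3k+1$ positive ones, and the boundary has $4k+2$ prongs. This leads to the following question.

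\begin{question}
Is every finite volume hyperbolic $3$-manifold even?
\end{question}

A positive answer would give Theorem \ref{A} for smooth Anosov flows.

\end{document}
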